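\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage[margin=27truemm]{geometry}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Oo}{\mathrm{O}}
\newcommand{\Uu}{\mathrm{U}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\EP}{\mathrm{EP}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sh}{\mathcal{F}}
\newcommand{\sm}{\mathbf{s}}
\newcommand{\tphi}{\tilde{\phi}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

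\title{The Prasad conjecture for $\Sp_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove the Prasad conjecture for $\Sp_{2n}$ over a quadratic extension of $p$-adic fields, for every $n$ and every generic $L$-packet.
\end{abstract}
\maketitle
\subsection*{Keywords} Galois pairs, the Prasad conjecture, Euler--Poincar\'e characteristic, endoscopy
\subsection*{MSC(2020)} 11F70$\cdot$22E35$\cdot$22E50
\tableofcontents

\section{Introduction}
Fix a finite extension $F$ of $\mathbb{Q}_p$, with no condition on $p$, and a quadratic extension $E/F$ with nontrivial automorphism $\sigma$ and quadratic character $\omega$. For a connected reductive $F$-group $\mathbf H$, put $H=\mathbf H(F)$ and $G=\mathbf H(E)$. A smooth representation $\pi$ of $G$ is called distinguished when
\[m(\pi)=\dim\Hom_H(\pi,\CC)\]
is positive.

Prasad \cite{Pra15} has conjectured a formula for such multiplicities in terms of base change of Langlands parameters. For $\Uu_n$ it is a theorem of Feigon--Lapid--Offen \cite{FLO12} and Beuzart-Plessis \cite{BP22}. Among symplectic groups it is known for $\SL_2$ \cite{AP03,Lu18}, and Lu \cite{Lu19} treats the distinguished tempered representations of $\Sp_4$, along with $\Uu_2$ and $\SO_4$. In higher rank, Matringe--Offen \cite{MO22} study distinction of induced representations. The closest result to ours is due to Beuzart-Plessis and Wan \cite{BPW23}. They give a necessary condition for a discrete $L$-packet of a classical group to be distinguished, and they compute the \emph{sum} of the multiplicities over the packet when every summand of its parameter is $\sigma$-invariant. (They also announce further work on the remaining discrete series.) Here we determine the individual multiplicities in all generic $L$-packets, tempered or not, for
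\[G_n=\Sp_{2n}(E),\qquad H_n=\Sp_{2n}(F).\]

Let $\mathfrak w$ be the Whittaker datum of $G_n$ defined by an $F$-rational pinning and a nontrivial additive character $\psi_0$ of $E$ which is trivial on $F$. We use Arthur's local Langlands correspondence \cite{Art13}, normalized by $\mathfrak w$. A parameter $\phi:WD_E\to\SO_{2n+1}(\CC)$ is a sum $\bigoplus n_\rho\rho$ of irreducible representations. A character of its component group $S_\phi$ is a family of signs $\lambda=(\lambda_\rho)$, indexed by the orthogonal summands, with $\prod\lambda_\rho^{n_\rho}=1$. We write $I(\phi,\lambda)$ for the standard module and $\pi(\phi,\lambda)$ for its Langlands quotient. Let $F(\phi)$ be the set of classes of parameters $\tphi:WD_F\to\SO_{2n+1}(\CC)$ whose base change $\Phi(\tphi)=\tphi|_{WD_E}$ is $\phi$.

\begin{thm}\label{main}
Let $\pi=\pi(\phi,\lambda)$ be an irreducible smooth representation of $\Sp_{2n}(E)$.
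\begin{enumerate}[(i)]
\item If $\pi$ is distinguished, then $F(\phi)\neq\emptyset$ and $\pi^\vee\cong\pi^\sigma$.
\item If $F(\phi)\neq\emptyset$ and $\pi$ is $\mathfrak w$-generic, then $\pi$ is distinguished.
\item If the $L$-packet of $\pi$ is generic, then
\begin{equation}\label{prasad}
\dim\Hom_{\Sp_{2n}(F)}(\pi,\CC)=\sum_{\tphi\in F(\phi)}m(\lambda,\tphi)\frac{\deg\Phi(\tphi)}{d_0(\tphi)},
\end{equation}
where
\begin{itemize}
\item $m(\lambda,\tphi)$ is $1$ if $\lambda$ is trivial on the image of $S_{\tphi}$, and $0$ otherwise;
\item $\deg\Phi(\tphi)$ is the local degree of $\Phi$, recalled in \S\ref{last};
\item $d_0(\tphi)$ is the index of the image of $S_{\tphi}$ in $S_\phi^{\mathrm{Gal}(E/F)}$.
\end{itemize}
\end{enumerate}
\end{thm}

Both sides of \eqref{prasad} will be computed explicitly. Group the summands of $\phi$ into classes $\{\rho,\rho^\vee,\rho^\sigma,\rho^{\sigma\vee}\}$, and attach one factor to each class as follows. The terminology is that of \cite[\S3]{GGP12}.
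\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|l|l}
type & $\rho$ & factor\\\hline
I & $\rho^\sigma\cong\rho\not\cong\rho^\vee$ & $2^{n_\rho}$\\
II & $\rho^\sigma\cong\rho$, symplectic & $2^{n_\rho/2}$\\
III & orthogonal, conjugate-orthogonal & $0$ if $\lambda_\rho=-1$; otherwise\\
& & $2^{(n_\rho+1)/2}$ ($n_\rho$ odd), $3\cdot2^{n_\rho/2-1}$ ($n_\rho$ even)\\
IV & orthogonal, conjugate-symplectic & $0$ ($n_\rho$ odd), $2^{n_\rho/2-1}$ ($n_\rho$ even)\\
V & $\rho^\sigma\cong\rho^\vee\not\cong\rho$ & $1$ if $\rho$ is conjugate-orthogonal or $n_\rho$ is even; else $0$\\
VI & $\rho^\sigma\not\cong\rho,\rho^\vee$ & $1$ if $n_\rho=n_{\rho^\sigma}$ and (when defined) $\lambda_\rho=\lambda_{\rho^\sigma}$; else $0$
\end{tabular}
\end{center}
Let $\mu(\phi,\lambda)$ be one half of the product of these factors.

\begin{thm}\label{standard}
Every standard module of $\Sp_{2n}(E)$ satisfies $m(I(\phi,\lambda))=\mu(\phi,\lambda)$.
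\end{thm}

The main tool concerns more general Galois pairs. Write $\Ho_i(\pi)=\Ho_i(H,\pi)$ for smooth homology, whose dual is $\Ext^i_H(\pi,\CC)$, and put $\EP(\pi)=\sum(-1)^i\dim\Ho_i(\pi)$. Let $\Theta_\pi$ be the character of $\pi$ and $D^H$ the absolute value of the Weyl discriminant.

\begin{thm}\label{EP}
Suppose that $\mathbf H$ is semisimple and splits over $E$, and that $\pi$ has finite length.
\begin{enumerate}[(i)]
\item The space $\Ho_*(\pi)$ is finite-dimensional, and
\[\EP(\pi)=\sum_T|W(H,T)|^{-1}\int_TD^H(t)\Theta_\pi(t)\,dt.\]
Here $T$ runs over the conjugacy classes of compact maximal tori of $H$, each of volume $1$.
\item If $\pi$ is irreducible and square-integrable, then $\Ho_i(\pi)=0$ for $i>0$.
\end{enumerate}
\end{thm}

Beuzart-Plessis \cite[Theorem 3]{BP18} proved that this integral equals $m(\pi)$ when $\pi$ is square-integrable. Part (i) is a case of a conjecture of Wan \cite[Conjecture 7.6]{Wan22}, which follows a proposal of Prasad; see \cite{Yan23} for other symmetric spaces.

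We stabilize the integral and apply it to elliptic tempered representations. Comparison with the bounds coming from the geometric lemma then gives the multiplicities when $\phi$ is discrete or nearly so. For a general tempered parameter we deform the representation, and show by invariant theory that its coinvariants form a module of a very simple shape.

\begin{rem}
Theorems \ref{main} and \ref{standard} use the local results of \cite{Art13} and two theorems of the preprint \cite{BPW23}, stated below as Theorem \ref{BPW}. Theorem \ref{EP} uses neither.
\end{rem}

\begin{rem}
For $n=2$ our values correct some entries in the case list of \cite[\S4]{Lu19}. Let $\chi_1,\chi_2$ be quadratic characters of $W_F$ with distinct nontrivial restrictions to $W_E$. For the restriction of $2\chi_1\oplus2\chi_2\oplus\mathbf1$ and $\lambda=1$ the multiplicity is $9$ rather than $8$; the ninth lift is $\chi_1\oplus\chi_1\omega\oplus\chi_2\oplus\chi_2\omega\oplus\mathbf1$. For $\mathbf 1\oplus2\rho$ with $\rho$ of type II it is $2$ rather than $1$.
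\end{rem}

Theorem \ref{EP} is proved in \S2, and \S3 collects what we need about parabolic induction. Square-integrable representations are treated in \S4 and tempered ones in \S5. The proofs of Theorems \ref{standard} and \ref{main} are completed in \S6.

\section{The Euler--Poincar\'e formula for Galois pairs}
Let $\mathbf H$ and $\pi$ be as in Theorem \ref{EP}. We work on the building $\B$ of $G$, as was done for the Steinberg representation in \cite{Bro14}. Triangulate $\B$ by its barycentric subdivision and call the open simplices cells. An element which stabilizes a cell fixes it pointwise. The set $\B^\sigma$ is a convex subcomplex, and its point nearest to $x$ is the midpoint $p(x)$ of $[x,\sigma x]$. Put
\[\Sigma_R=\{x\in\B:d(x,\B^\sigma)\le R\}.\]
This convex set is compact modulo $H$, because $g\mapsto g^{-1}\sigma(g)$ is a closed embedding of $H\backslash G$ in $G$.

Fix a large integer $r$. Let $U_x=G_{x,r+}$ be the Moy--Prasad group and $e_x$ its idempotent. They depend only on the cell $c$ of $x$, and are also denoted $U_c,e_c$. We have $\sigma(U_x)=U_{\sigma x}$, and the following facts are standard (see \cite[I.2, I.3, II.3]{SS97}).
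\begin{enumerate}[label=(B\arabic*)]
\item If $z$ lies in the closure of the cell of $y$, then $U_z$ is normal in $U_y$. Since $r$ is large, $\log$ induces an isomorphism of $U_y/U_z$ with the quotient of the corresponding lattices.
\item If $y\in[x,x']$, then $U_y=(U_y\cap U_x)(U_y\cap U_{x'})$.
\item The chain complex $\bigoplus_c\pi^{U_c}$ is a projective resolution of $\pi$.
\end{enumerate}

\begin{lem}\label{groups}
We have $U_y=(U_y\cap U_x)(U_y\cap H)U_z$ in each of the following cases:
\begin{enumerate}[(a)]
\item $y\in[x,p(x)]$ is close enough to $x$, and $z=x$;
\item $y=p(x)$, and $z$ lies in the closure of the cell of $y$.
\end{enumerate}
\end{lem}
\begin{proof}
The right side is a group by (B1). By (B2) it suffices to show that it contains every $u\in U_y\cap U_{\sigma x}$. In both cases $\sigma(u)\in U_y\cap U_x$. The element $\exp(\log u+\log\sigma(u))$ lies in $U_y\cap H$, and is congruent to $\sigma(u)u$ modulo $U_z$.
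\end{proof}

For a closed subgroup $L\subset G$, let $\Sh_L$ be the sheaf on $L\backslash\B$, constant on cells, whose stalk at $x$ is $(\pi^\vee)^{L_xU_x}$. The map from this stalk to the stalk at a nearby point $x'$ is $e_{x'}$. Its cellular cochains are the $L$-invariant linear forms on the complex (B3), so
\[\Ho^*(L\backslash\B,\Sh_L)=\Ext^*_L(\pi,\CC).\]

\begin{lem}\label{retract}
Let $Z\subset\Sigma$ be closed $L$-stable subsets of $\B$, with $\Sigma$ convex. Let $q:\Sigma\to Z$ be a continuous $L$-equivariant retraction which is constant on each segment $[x,q(x)]$. Suppose that $U_{x'}\subset L_xU_x$ whenever $x'\in[x,q(x)]$ is close enough to $x$. Then restriction $\Ho^*(L\backslash\Sigma,\Sh_L)\to\Ho^*(L\backslash Z,\Sh_L)$ is bijective.
\end{lem}
\begin{proof}
For such $x'$ we have $L_{x'}=L_x$, so the map from the stalk at $x$ to the stalk at $x'$ is bijective. Hence the cohomology of $[x,q(x)]$, with coefficients pulled back from $\Sh_L$, is the stalk at $q(x)$. Put $X=L\backslash\Sigma$ and let $h$ be the geodesic homotopy from the identity to $q$. By proper base change, restriction to $X\times\{1\}$ is a bijection
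\[\Ho^*(X\times[0,1],h^*\Sh_L)\longrightarrow\Ho^*(X,q^*\Sh_L).\]
Compose $q^*$, the inverse of this bijection, and restriction to $X\times\{0\}$. The result sends $u|_{L\backslash Z}$ to $(h^*u)|_{X\times\{0\}}=u$, so it is a left inverse of the map in the statement. It is a right inverse because $h$ is stationary on $Z$.
\end{proof}

Let $\chi$ be the compactly supported Euler characteristic of semialgebraic sets. We use integration against $\chi$ and its Fubini theorem. The sets that occur are finite unions of semialgebraic ones, since $d(x,y)^2$ is a polynomial on any product of two cells. For $g\in G$ and $x\in\B^g$ put $\theta_g(x)=\tr(\pi(g)e_x)$; these numbers are bounded. For regular semisimple $\gamma$ put $\ell(\gamma)=1+|\log D^G(\gamma)|$.

Write $\B(y,R)$ for a closed ball, and fix $x_0\in\B^\sigma$. For a fixed maximal torus $T'$ of $G$ and regular $\gamma\in T'$, we have the standard estimate \cite[(1.2.1), (1.2.2)]{BP18}
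\begin{equation}\label{tube}
\B^\gamma\subset T'\cdot\B(x_0,C\ell(\gamma)).
\end{equation}
The next lemma is an effective version of a character formula of the kind studied in \cite{MS12}. The retraction in its proof is related to the one in \cite{BKV16}.

\begin{lem}\label{ball}
There is a constant $C_0$ such that, for all $y\in\B$, all regular semisimple $\gamma\in G_y$ and all $R\ge C_0\ell(\gamma)$,
\[\int_{\B(y,R)^\gamma}\theta_\gamma\,d\chi=\Theta_\pi(\gamma).\]
\end{lem}
\begin{proof}
Call the left side $\tau(\gamma)$. It is defined on all of $G_y$, and is the character of the virtual representation $\sum_c\chi(c\cap\B(y,R))\,\pi^{U_c}$. Put $K=G_{y,(r+j)+}$ with $j\ge1$.

Given $x$, choose an apartment containing $x$ and $y$, and simple roots $\alpha_i$ for which $x-y$ is dominant. Define $q(x)$ by
\[\alpha_i(q(x)-y)=\min(\alpha_i(x-y),j).\]
The value of any root at $q(x)$ lies between its values at $x$ and $y$. So $q(x)$ lies in every apartment containing $x$ and $y$, and is independent of the choices. Thus $q$ is a continuous $G_y$-equivariant retraction onto a set $Z\subset\B(y,C_1j)$, and it preserves the balls around $y$. A positive root $\alpha$ which is not constant on $[x,q(x)]$ satisfies $\alpha(x'-y)\ge j$ on this segment. Hence every root subgroup of $U_{x'}$ lies in $U_x$ or in $K$, and $U_{x'}\subset K_xU_x$ for $x'$ near $x$ on the segment.

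Let $R\ge C_1j$. Lemma \ref{retract}, applied to $\B$ and to $\B(y,R)$, gives $G_y$-equivariantly
\[\Ho^*(K\backslash\B(y,R),\Sh_K)=\Ext_K^*(\pi,\CC)=(\pi^K)^*.\]
So the mean of $\tau$ over $\gamma K$ is $\tr(\pi(\gamma)e_K)$.

We now show that $\tau$ is constant on $\gamma K$ when $j\ge C_2\ell$, where $\ell=\ell(\gamma)$. There are finitely many classes of maximal tori, so we may assume that $\gamma$ lies in a fixed $T'$. After translating $y$ by $T'$, we may also assume $d(x_0,y)\le C\ell$. Take $t\in T'\cap G_{x_0,C'\ell}$, with $C'$ large. Then $D^G(\gamma t)=D^G(\gamma)$, and $t\in U_x$ for every $x$ in the right side of \eqref{tube}. Therefore $\B^{\gamma t}=\B^\gamma$ and $\theta_{\gamma t}=\theta_\gamma$, so that $\tau(\gamma t)=\tau(\gamma)$. The map
\[(X,Y)\longmapsto\log\big(\gamma^{-1}\exp(X)\gamma\exp(Y)\exp(-X)\big),\qquad X\in(\mathrm{Lie}\,T')^\perp,\ Y\in\mathrm{Lie}\,T',\]
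is analytic and bounded near $0$, uniformly in $\gamma$. The inverse of its differential at $0$ has norm $O(D^G(\gamma)^{-1})$. By Hensel's lemma, every element of $\gamma K$ is $G_y$-conjugate to some $\gamma t$ as above, once $j\ge C_2\ell$.

Thus $\tau(\gamma)=\tr(\pi(\gamma)e_K)$ whenever $j\ge C_2\ell$ and $R\ge C_1j$. Taking $R$ large shows that the right side is independent of $j\ge C_2\ell$, so it equals $\Theta_\pi(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{EP}]
By Lemma \ref{groups}(a), Lemma \ref{retract} applies with $L=H$ and $q=p$. So for every $R\geq0$,
\begin{equation}\label{core}
\Ext_H^*(\pi,\CC)=\Ho^*(H\backslash\B^\sigma,\Sh_H)=\Ho^*(H\backslash\Sigma_R,\Sh_H).
\end{equation}

(i) Finiteness follows from \eqref{core}. We also obtain $\EP(\pi)=\int_Hf_R$, where
\[f_R(h)=\sum_{c\in H\backslash\B}\frac{\chi(c\cap\Sigma_R)}{\vol(H_c)}\,\mathbf 1_{H_c}(h)\tr(\pi(h)e_c).\]
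By convexity the integers $\chi(c\cap\Sigma_R)$ are bounded.

Let $T=\mathbf T(F)$ be any maximal torus of $H$. Evaluating the $E$-rational cocharacters of $\mathbf T$ at a uniformizer of $F$ gives a cocompact lattice $\Lambda_E\subset\mathbf T(E)$, and $\Lambda=\Lambda_E^\sigma$ is a cocompact lattice in $T$. Give $T/\Lambda$ volume $1$. The orbital integral of $f_R$ at a regular $t\in T$ is
\[O_R(t)=\int_{\Lambda\backslash(\Sigma_R\cap\B^t)}\theta_t\,d\chi.\]
It vanishes unless $t$ lies in the maximal compact subgroup of $T$, which we now assume.

By Harish-Chandra's bound on orbital integrals, the number of $\Lambda_E$-orbits of cells in $\B^t$ is $O(D^G(t)^{-1/2})$, and $D^G(t)^{1/2}=D^H(t)$. By \eqref{tube}, each orbit contains a cell $c$ at distance $O(\ell(t))$ from $x_0$. If $a\in\Lambda_E$ and $ac$ meets $\Sigma_R$, then $a^{-1}\sigma(a)$ moves $x_0$ by $O(R+\ell(t))$. This leaves $O((R+\ell(t))^d)$ classes $a\bmod\Lambda$, where $d=\dim\B$. Hence
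\begin{equation}\label{bound}
D^H(t)|O_R(t)|\ll(R+\ell(t))^d.
\end{equation}

Put $Y=\B^\sigma\cap\B^t$. For $x\in\B^t$ we have $p(x)\in Y$. So the compact convex set $Y\cap\B(x,R)$ has Euler characteristic $1$ if $x\in\Sigma_R$, and is empty otherwise. Integrate $\theta_t(x)$ in two ways over
\[\Lambda\backslash\{(x,y)\in\B^t\times Y:d(x,y)\le R\}.\]
For $R\ge C_0\ell(t)$, Lemma \ref{ball} gives $O_R(t)=\Theta_\pi(t)\chi(\Lambda\backslash Y)$. The lattice $\Lambda$ acts freely and cocompactly on the contractible complex $Y$. So $\chi(\Lambda\backslash Y)$ is $1$ if $T$ is compact and $0$ otherwise. In particular $O_R(t)$ is constant for $R\ge C_0\ell(t)$, and \eqref{bound} gives $D^H(t)|O_R(t)|\ll\ell(t)^d$ uniformly in $R$. This bound is integrable. Letting $R\to\infty$ in the Weyl integration formula for $\int_Hf_R$ proves (i).

(ii) We show that every class in \eqref{core} is represented by a square-summable cocycle on $\B$. The map $p$ is $1$-Lipschitz and $H\backslash\B^\sigma$ is compact. So $p$ has an $H$-equivariant simplicial approximation $s:\B'\to\B^\sigma$, where $\B'$ is an iterated barycentric subdivision of $\B$. Given an invariant cocycle $u$ on $\B^\sigma$, put $u'(c)=e_cu(s(c))$ for each oriented cell $c$ of $\B'$, with $u=0$ on degenerate simplices.

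Let $c$ be a cell of dimension $\deg u+1$, with faces $c_i$, and let $x\in c$. Then $s(c)$ is a face of the cell of $p(x)$. The coboundary of $u'$ at $c$ is $e_xv$, where $v=\sum(-1)^iu(s(c_i))$. Lemma \ref{groups}(b), applied to each term, gives $e_xv=e_xe_{p(x)}v$. This vanishes because $e_{s(c)}v=0$. So $u'$ is a cocycle. On $\B^\sigma$ the map $s$ approximates the identity, so $u'$ restricts to the class of $u$. Finally,
\[\sum_{c\in H\backslash\B'}\frac{\|u'(c)\|^2}{\vol(H_c)}=\sum_{c_0\in H\backslash\B^\sigma}\frac1{\vol(H_{c_0})}\sum_{s(c)=c_0}\|e_cu(c_0)\|^2<\infty,\]
since the outer sum is finite and the coefficients of $\pi^\vee$ are square-integrable.

It follows that the natural map
\[\Ext^i_G(\pi,L^2(H\backslash G)^\infty)\longrightarrow\Ext^i_G(\pi,C^\infty(H\backslash G))=\Ext^i_H(\pi,\CC)\]
is surjective. The representation $L^2(H\backslash G)$ is tempered \cite{BP18}, so its smooth vectors form a module over the Schwartz algebra of $G$. The groups on the left can be computed over that algebra, where $\pi$ is projective \cite{Mey06,OS13a}. They therefore vanish for $i>0$.
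\end{proof}

\section{Distinction of induced representations}
We write $\times$ and $\rtimes$ for normalized induction. For a bounded irreducible $\rho$, let $\delta_\rho$ be the corresponding discrete series of a general linear group. If $\phi'$ is tempered and $\tau$ is tempered with parameter $\psi$, then \cite[\S2.4]{Art13}
\begin{equation}\label{LIR}
\tau\rtimes\pi(\phi',\lambda')=\bigoplus_{\lambda\text{ extending }\lambda'}\pi(\phi'\oplus\psi\oplus\psi^\vee,\lambda).
\end{equation}
We first recall the results for general linear groups.

\begin{thm}\label{GL}
Let $\tau$ be an irreducible tempered representation of $\GL_k(E)$ with parameter $\psi$.
\begin{enumerate}[(i)]
\item \cite{Fli91,Kab04,AR05,Mat11} The space $\Ho_0(\GL_k(F),\tau)$ has dimension $1$ if $\psi$ is conjugate-orthogonal, and is zero otherwise.
\item \cite{FLO12,BP22} Let $\Uu$ run over the unitary groups of the two Hermitian forms of rank $k$. Then $\bigoplus_\Uu\Ho_0(\Uu,\tau)$ is zero unless $\psi^\sigma\cong\psi$. In that case its dimension is $2^j$, where $j$ counts the $\sigma$-invariant irreducible summands of $\psi$ with multiplicity.
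\item \cite{Mey06,OS13b} For a unitary discrete series $\delta$, the homology $\Ho_*(\GL_k(E),\delta\otimes\tau)$ is zero unless $\tau\cong\delta^\vee$. In that case its Poincar\'e polynomial is $1+q$.
\end{enumerate}
\end{thm}
Apply Theorem \ref{EP}(ii) to $\mathrm{SU}_k$ and $\SL_k$. It shows that $\Ho_i(\Uu,\delta)=0$ for $i>0$. It also gives $\Ho_*(\GL_k(F),\delta)=\Ho_*(F^\times,\Ho_0(\SL_k(F),\delta))$, which has Poincar\'e polynomial $1+q$ or $0$, according to (i).

The $H_n$-orbit of an isotropic $k$-plane $Y\subset E^{2n}$ is determined by $a=\dim(Y\cap\sigma Y)$ and by the skew-Hermitian form $\langle y,\sigma y'\rangle$ on $Y$. Let $c$ be the rank of this form and put $b=k-a-c$. By the geometric lemma \cite{Off17,MO22} and Shapiro's lemma, any $\tau\rtimes\pi'$ has an $H_n$-stable filtration whose piece for this orbit has homology
\begin{equation}\label{orbit}
\Ho_*\big(\GL_a(F)\times\GL_b(E)\times\Uu_c\times H_{n-k-b},\ r_{a,b,c}(\tau)\otimes r_b(\pi')\big).
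\end{equation}
Here $r$ denotes normalized Jacquet modules, and $\GL_b(E)$ acts on the two of them through $g$ and $\sigma(g)$. For a Galois pair the modulus characters cancel. The open orbits $c=k$ give a submodule, and the closed orbit $a=k$ gives a quotient.

Define $e(\xi)\in\mathbb R$ by $|\omega_\xi|=|\cdot|^{e(\xi)}$, where $\omega_\xi$ is the central character. Central elements act trivially on homology. So a subquotient $\tau_1\otimes\tau_2\otimes\tau_3\otimes\xi\otimes\pi''$ contributes to \eqref{orbit} only if
\begin{equation}\label{exponent}
e(\tau_1)=0,\qquad e(\tau_1)+e(\tau_2)+e(\xi)=0.
\end{equation}
If $\tau$ and $\pi'$ are tempered, then $e(\tau_1)$, $e(\tau_1)+e(\tau_2)$ and $e(\xi)$ are nonnegative by Casselman's criterion, so all three must vanish.

We also need families. Put
\[\delta_x=\delta\otimes\Big(\frac{1+x}{1-x}\Big)^{\mathrm{val}\circ\det},\qquad\text{so that}\quad(\delta_x)^\vee=(\delta^\vee)_{-x}.\]
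By a \emph{family} we mean a representation $\delta_{1,y_1}\times\dots\times\delta_{l,y_l}\rtimes\pi^\flat$, where the $\delta_j$ are unitary discrete series, $\pi^\flat$ is irreducible and tempered, and each $y_j$ is either $0$ or a variable of its own. We allow $l=0$. The coefficient ring $S$ is the polynomial ring in the variables, localized at the origin. Tensor products of modules in different variables are localized in the same way.

\begin{lem}\label{peel}
Let $V$ be a family as above, let $\delta=\delta_\rho$ with $\dim\rho=k$, and let $y$ be $0$ or a new variable. The pieces of $\delta_y\rtimes V$ which can have nonzero homology give, from bottom to top:
\begin{enumerate}
\item[(o)] $\bigoplus_\Uu\Ho_0(\Uu,\delta_y)\otimes\Ho_*(V)$;
\item[(p)] $\Ho_*(\GL_k(E)\times H_{n-2k},\delta^\sigma_y\otimes r_k(V))$;
\item[(c)] $\Ho_*(\GL_k(F),\delta_y)\otimes\Ho_*(V)$.
\end{enumerate}
Only those terms of $r_k(V)$ whose first factor specializes to $\delta^{\sigma\vee}$ contribute to \textup{(p)}. If the parameter of $\pi^\flat$ does not contain $\rho^\sigma\oplus\rho^{\sigma\vee}$, these terms are among $\delta_{j,y_j}\otimes V^j$ and $(\delta_{j,y_j})^\vee\otimes V^j$, where $V^j$ is $V$ with the $j$-th factor omitted.
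\end{lem}
\begin{proof}
Condition \eqref{exponent} applies at the origin, since an element of $S$ which is nonzero there is a unit. The proper Jacquet modules of $\delta$ have strictly positive exponents, so one of $a,b,c$ equals $k$. In (p) only terms with $e(\xi)=0$ remain. These are tempered, and Theorem \ref{GL}(iii) applies to them. By \cite[III.3]{Wal03}, such a $\xi$ is a product of some of the $\delta_{j,y_j}$ or their duals, and of a tempered representation whose parameter $\psi$ has $\psi\oplus\psi^\vee$ contained in the parameter of $\pi^\flat$. It is square-integrable only if it has a single factor.
\end{proof}

Put $\beta(\pi)=\sum_i\dim\Ho_i(\pi)q^i$. Inequalities between polynomials are meant coefficientwise.

\begin{coro}\label{betti}
Let $\rho$ be irreducible and orthogonal, and let $\pi'$ be irreducible and tempered, with parameter $\phi'$ not containing $\rho$. Put $\delta=\delta_\rho$.
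\begin{enumerate}[(a)]
\item In type III, $\beta(\delta\rtimes\pi')\le(3+q)\beta(\pi')$.
\item In type IV, $\beta(\delta\rtimes\pi')=2\beta(\pi')$.
\item In type VI, $\beta(\delta\rtimes\pi')=0$ if $\rho^\sigma$ occurs at most once in $\phi'$. If it occurs exactly twice, write $\pi'\subset\delta^\sigma\rtimes\pi''$. Then $\beta(\delta\rtimes\pi')=(1+q)\beta(\pi'')$, and $\Ho_0(\delta_x\rtimes\pi')\cong\Ho_0(\pi'')$ is killed by $x$.
\end{enumerate}
\end{coro}
\begin{proof}
The pieces present are (o) and (c) in type III, (o) in type IV, and (p) in type VI. In the last case, the terms of $r_k(\delta^\sigma\rtimes\pi'')$ with first factor $\delta^\sigma$ are two copies of $\delta^\sigma\otimes\pi''$. By Frobenius reciprocity, each of the two summands of $\delta^\sigma\rtimes\pi''$ has one of them.
\end{proof}

\section{The Prasad conjecture for square-integrable representations}
Let $\D$ be the set of multiplicity-free sums of irreducible orthogonal representations of $WD_E$, of any dimension and determinant. An element $\phi\in\D$ is conjugate-orthogonal exactly when it is $\sigma$-stable and has no summand of type IV. In that case let $\nu(\phi)$ be the number of $\sigma$-orbits of its summands.

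\subsection{Stabilization}
The stable regular elliptic classes of $H_n$ correspond to their characteristic polynomials $P$. The algebra $K=F[X]/(P)$ is a product of fields $K_i$, $i\in I(P)$, each quadratic over the fixed field $K_i^+$ of $X\mapsto X^{-1}$. The rational classes with polynomial $P$ form a torsor under $\prod_i(K_i^+)^\times/NK_i^\times$, which has order $2^{|I(P)|}$.

The measure in Theorem \ref{EP} induces a measure $dP$. It is the sum, over isomorphism classes of such algebras with involution, of $|\mathrm{Aut}K|^{-1}$ times the image of the Haar probability measure on the norm one group of $K$. From this description, for fixed degrees of $P_1$ and $P_2$,
\begin{equation}\label{measure}
\int\sum_{P=P_1P_2}f(P_1,P_2)\,dP=\iint f(P_1,P_2)\,dP_1\,dP_2.
\end{equation}

Let $\phi\in\D$ and $\eta=\det\phi$. If $\dim\phi=2b+1$, take the stable character of $G_b$ with parameter $\phi\otimes\eta$. If $\dim\phi=2b$, take the stable character with parameter $\phi$ of the quasi-split group $\SO_{2b}^\eta(E)$ of discriminant $\eta$. Multiply it by the square root of the Weyl discriminant, sum over the stable classes with polynomial $P$, and call the result $\Xi_\phi(P)$. In the even case these classes are permuted by $\Oo_{2b}$, so the outer ambiguity in \cite{Art13} is harmless. Define $\sm(0)=1$, put $\sm(\phi)=0$ if $\eta|_{F^\times}\ne1$, and otherwise put
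\[\sm(\phi)=\epsilon\int2^{|I(P)|}\Xi_\phi(P)\,dP,\qquad\epsilon=\begin{cases}2&\text{if }\dim\phi\text{ is odd},\\1&\text{if }\dim\phi\text{ is even}.\end{cases}\]

Suppose $\phi\ne0$ and $\eta|_{F^\times}=1$. By \cite[Theorem 3]{BP18}, $\frac12\sm(\phi)$ is the sum of the multiplicities over the corresponding packet. In the even case one also sums over the two quasi-split $F$-forms of $\SO^\eta_{2b}$ with discriminants above $\eta$; there a stable class contains $2^{|I(P)|-1}$ rational classes. In particular $\sm(\phi)$ is a nonnegative even integer. In this notation, \cite[Theorems 1.6 and 1.7]{BPW23} and Theorem \ref{GL}(i) give the following.

\begin{thm}[Beuzart-Plessis--Wan]\label{BPW}
Let $\phi\in\D$. If $\phi$ is not conjugate-orthogonal, then $\sm(\phi)=0$. If $\phi$ is a sum of $l$ representations of type III, then $\sm(\phi)=2^l$.
\end{thm}

For $\psi\in\D$ contained in $\phi$, write $\lambda(\psi)=\prod_{\rho\subset\psi}\lambda_\rho$.

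\begin{prop}\label{stab}
Let $\phi=\phi_1\oplus\phi_2$ be a parameter of $G_n$, where $\phi_1,\phi_2\in\D$ need not be disjoint. Then
\[\sum_\lambda\lambda(\phi_2)\,\EP(\pi(\phi,\lambda))=\tfrac12\,\sm(\phi_1)\sm(\phi_2).\]
\end{prop}
\begin{proof}
Since $\lambda(\phi_1)=\lambda(\phi_2)$, we may assume that $\dim\phi_2=2b$ is even. Put $\eta=\det\phi_2$ and $G'=G_{n-b}\times\SO^\eta_{2b}(E)$. Let $\Theta'$ be the stable character of $G'$ with parameter $(\phi_1\otimes\eta,\phi_2)$. For regular $t\in H_n$, the character identity \cite[Theorem 2.2.1]{Art13} reads
\[D^H(t)\sum_\lambda\lambda(\phi_2)\Theta_{\pi(\phi,\lambda)}(t)=\sum_y\Delta(y,t)D^{G'}(y)^{1/2}\Theta'(y).\]
Here $\Delta$ is the $\mathfrak w$-normalized transfer factor without $\Delta_{IV}$, and $y$ runs over the stable classes matching $t$. Let $t$ be elliptic with polynomial $P$. Each $y$ gives a factorization $P=P_1P_2$ into reciprocal polynomials over $E$. By Waldspurger's formula \cite[Proposition 1.10]{Wal10},
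\[\Delta(y,t)=\varepsilon(\tfrac12,\eta,\psi_0)^{\pm1}\prod_w\mathrm{sgn}_w(C).\]
The product is over the field factors $w$ of the $K_i^+\otimes E$ which belong to $P_2$, and $\mathrm{sgn}_w$ is the character attached to the corresponding quadratic algebra in $K\otimes E$. The element $C$ is $c\,P'(X)P(-1)X^{1-n}$, where $c\in K^\times$ describes the rational class of $t$, multiplied by a constant that depends on the pinning. Our pinning is $F$-rational, so $C=(C_i)\in\prod(K_i^+)^\times$. As $t$ runs over the classes with polynomial $P$, the element $C$ runs over this group modulo norms. There are three cases.
\begin{itemize}
\item If $E\not\subset K_i$, there is one factor $w$, and $\mathrm{sgn}_w(C_i)=\mathrm{sgn}_{K_i/K_i^+}(C_i^2)=1$.
\item If $E\subset K_i$ and $E\not\subset K_i^+$, there is one factor. Its quadratic algebra is split, so $\mathrm{sgn}_w=1$.
\item If $E\subset K_i^+$, there are two factors, exchanged by $\sigma$. Each gives $\mathrm{sgn}_{K_i/K_i^+}(C_i)$.
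\end{itemize}
Hence $\sum_t\Delta(y,t)=0$ unless $P_2\in F[X]$. If $P_2\in F[X]$, its discriminant lies in $F^\times$, so $\eta|_{F^\times}=1$. The root number is then $1$ by \cite[Proposition 5.2]{GGP12}, and $\sum_t\Delta(y,t)=2^{|I(P_1)|+|I(P_2)|}$. Now apply Theorem \ref{EP}(i) and \eqref{measure}.
\end{proof}

\subsection{The stable multiplicities}
Let $\pi_0=\pi(\phi_0,\lambda_0)$ be square-integrable and let $\psi\in\D$ be disjoint from $\phi_0$. Put
\[T_\psi(\pi_0)=\sum_{\lambda\text{ extending }\lambda_0}\lambda(\psi)\,\EP(\pi(\phi_0\oplus2\psi,\lambda)).\]
Then $T_0(\pi_0)=m(\pi_0)$ by Theorem \ref{EP}(ii). For each decomposition $\phi_0=\phi_1\oplus\phi_2$, Proposition \ref{stab} gives
\begin{equation}\label{T}
\sum_{\lambda_0}\lambda_0(\phi_2)\,T_\psi(\pi(\phi_0,\lambda_0))=\tfrac12\,\sm(\phi_1\oplus\psi)\,\sm(\phi_2\oplus\psi).
\end{equation}
Call $o=\rho\oplus\rho^\sigma$ a \emph{pair} if $\rho$ is orthogonal of type VI.

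\begin{lem}\label{pair}
Every pair satisfies $\sm(o)\ge2$.
\end{lem}
\begin{proof}
Take $\phi_0=\mathbf 1$, so that $\pi_0$ is the trivial representation of $G_0$. Let $\delta=\delta_\rho$, let $\pi'$ be a summand of $\delta^\sigma\rtimes\pi_0$, and put $V=\delta_x\rtimes\pi'$ and $I=V/xV$. By Corollary \ref{betti}(c), $\beta(I)=1+q$ and $\Ho_0(V)=\CC$. So multiplication by $x$ on $V$ yields isomorphisms
\[\Ho_1(I)\longrightarrow\Ho_0(V)\longrightarrow\Ho_0(I).\]
The normalized intertwining operator is an automorphism of $V$ which is semilinear for $x\mapsto-x$. It anticommutes with the first map and commutes with the second, and it acts by a scalar on each of the two summands of $I$. Hence $\Ho_0(I)$ and $\Ho_1(I)$ come from different summands, whose Euler characteristics are $1$ and $-1$. The same holds with $\rho$ and $\rho^\sigma$ exchanged, so $T_o(\pi_0)=\pm4$. By \eqref{T}, the nonnegative even integer $\sm(o)$ is nonzero.
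\end{proof}

\begin{prop}\label{stable}
If $\phi\in\D$ is conjugate-orthogonal, then $\sm(\phi)=2^{\nu(\phi)}$.
\end{prop}
\begin{proof}
By Theorem \ref{BPW}, it suffices to show that $\sm(\phi\oplus o)=2\sm(\phi)$ when $\phi$ is conjugate-orthogonal and $o$ is a pair disjoint from it. We use two inequalities. Since multiplicities are nonnegative, \eqref{T} with $\psi=0$ gives
\begin{equation}\label{lower}
\sm(\phi_0)\ge\sm(\phi_1)\sm(\phi_2).
\end{equation}
By Corollary \ref{betti}(c) we have $T_o(\pi_0)\le4m(\pi_0)$. Summing over $\lambda_0$ gives
\begin{equation}\label{upper}
\sm(\phi_0\oplus o)\sm(o)\le4\sm(\phi_0).
\end{equation}

Suppose first that $\dim\phi$ is odd. Twisting by a character of type III preserves pairs, and by definition it preserves $\sm$ in odd dimension. Twist so that $\det(\phi\oplus o)=1$. Then \eqref{lower} and Lemma \ref{pair} give $\sm(\phi\oplus o)\ge2\sm(\phi)$. Twist instead so that $\det\phi=1$. Then \eqref{upper} and Lemma \ref{pair} give the opposite inequality. This settles the odd case. It also shows that \eqref{upper} is an equality for conjugate-orthogonal $\phi_0$, so that $T_o(\pi_0)=4m(\pi_0)$ for every $\lambda_0$.

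If $\dim\phi$ is even, let $\rho_0=\det\phi\otimes\mathrm{Sym}^{2j}$, where $\mathrm{Sym}^{2j}$ is a representation of the $\SL_2(\CC)$ in $WD_E$ and $j$ is large. Put $\phi_0=\rho_0\oplus\phi$. Comparing \eqref{T} for $\psi=o$ and $\psi=0$ gives
\[\sm(\rho_0\oplus o)\sm(\phi\oplus o)=4\sm(\rho_0)\sm(\phi).\]
Since $\sm(\rho_0)=2$ and $\sm(\rho_0\oplus o)=4$, the claim follows.
\end{proof}

\begin{coro}\label{discrete}
If $\phi$ is discrete, then $m(\pi(\phi,\lambda))=\mu(\phi,\lambda)$.
\end{coro}
\begin{proof}
We invert \eqref{T} with $\psi=0$. If $\phi$ is not conjugate-orthogonal, every term vanishes. Otherwise let $\phi$ consist of $l$ summands of type III and $w$ pairs. Among the $2^{l+2w}$ choices of $\phi_2$, the $2^{l+w}$ which are $\sigma$-stable give $2^{l+w-1}$, and the others give $0$. So the multiplicity is $2^{l-1}$ if $\lambda(\phi_2)=1$ for all $\sigma$-stable $\phi_2$, and is $0$ otherwise.
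\end{proof}

\section{The Prasad conjecture for tempered representations}
\begin{thm}\label{tempered}
If $\phi$ is tempered, then $m(\pi(\phi,\lambda))=\mu(\phi,\lambda)$.
\end{thm}
We argue by induction on $n$, and assume throughout this section that the theorem holds in smaller rank.

\begin{prop}\label{elliptic}
Theorem \ref{tempered} holds if all summands of $\phi$ are orthogonal and have multiplicity at most $2$.
\end{prop}
\begin{proof}
Write $\phi=\phi_0\oplus2\psi$ as in \eqref{T}. By Corollary \ref{discrete} we may assume $\psi\ne0$. Fix $\pi_0=\pi(\phi_0,\lambda_0)$, and let $I=\bigoplus_\lambda\pi_\lambda$ be induced from $\pi_0$ and the $\delta_\rho$ with $\rho\subset\psi$. If $\psi$ is not $\sigma$-stable, then $m(I)=0$ by Corollary \ref{betti}(c), and $\mu=0$ as well.

So let $\psi$ consist of $u$ summands of type III, $v$ of type IV, and $w$ pairs. Call $\lambda$ good if $\lambda(o)=1$ whenever $o\subset\psi$ is a pair or a summand of type III. There are $2^{v+w}$ good characters. We must show that $m(\pi_\lambda)$ is $3^um(\pi_0)$ for these, and $0$ for the others. Fourier inversion in \eqref{T}, with Theorem \ref{BPW} and Proposition \ref{stable}, gives
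\[T_\psi(\pi_0)=\begin{cases}4^{u+w}m(\pi_0)&\text{if }v=0,\\0&\text{if }v>0.\end{cases}\]

Suppose $v=0$. Corollary \ref{betti} gives $\beta(I)\le(3+q)^u(2+2q)^wm(\pi_0)$, so
\[T_\psi(\pi_0)=\sum_{\lambda,i}(-1)^i\lambda(\psi)\dim\Ho_i(\pi_\lambda)\le\beta(I)|_{q=1}\le4^{u+w}m(\pi_0).\]
Equality holds throughout. Hence $m(I)=3^u2^wm(\pi_0)$, and $m(\pi_\lambda)=0$ if $\lambda(\psi)=-1$.

For general $v$, Corollary \ref{betti}(b) now gives
\begin{equation}\label{total}
m(I)=3^u2^{v+w}m(\pi_0).
\end{equation}
Suppose $\lambda$ is not good, say $\lambda(o)=-1$. Then $\pi_\lambda$ is a summand of a representation induced from a member of the packet of $\phi_0\oplus2o$, and this member is not distinguished by the previous paragraph. Corollary \ref{betti} gives $m(\pi_\lambda)=0$.

If $u+w>0$, then Corollary \ref{betti}(a) or (c) and induction give $m(\pi_\lambda)\le3^um(\pi_0)$. By \eqref{total}, equality holds for every good $\lambda$.

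If $u=w=0$, then $I$ has no higher homology. By \eqref{total}, it suffices to show that $\sum_\lambda\lambda(\psi')m(\pi_\lambda)=0$ for $0\ne\psi'\subset\psi$. For $\psi'=\psi$ this sum is $T_\psi(\pi_0)=0$. Otherwise choose $\rho\subset\psi$ outside $\psi'$. The sum of $m(\pi_\lambda)$ over the two values of $\lambda_\rho$ is the constant $2m(\pi_0)$, by Corollary \ref{betti}(b) and induction. So the whole sum vanishes.
\end{proof}

From now on $S=\CC[x_1,\dots,x_r]_{(x_1,\dots,x_r)}$. For a Weyl group $W$ acting on the variables, put $A=S^W$, with maximal ideal $\mathfrak m_A$, and let $J$ be the product of the positive roots. Recall that $S$ is free of rank $|W|$ over $A$, that $J$ is the Jacobian of $A\to S$ up to a scalar, and that $J\notin\mathfrak m_AS$.

\begin{lem}\label{free}
Let $N$ be a finitely generated $A$-module. If $M=N\otimes_AS$ has a free submodule $M^\circ$ with $JM\subset M^\circ$, then $N$ is free.
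\end{lem}
\begin{proof}
Multiplication by $J$ on $M$ factors through a free module. So it kills
\[\mathrm{Tor}_1^S(M,S/\mathfrak m_AS)=\mathrm{Tor}^A_1(N,\CC)\otimes_\CC S/\mathfrak m_AS.\]
Since $J\notin\mathfrak m_AS$, we get $\mathrm{Tor}_1^A(N,\CC)=0$.
\end{proof}

Let $\delta=\delta_\rho$, let $\pi^\flat$ be irreducible and tempered with parameter $\phi^\flat$, and put
\[V_r=\delta_{x_1}\times\dots\times\delta_{x_r}\rtimes\pi^\flat,\qquad M_r=\Ho_0(V_r).\]
The fibre of $M_r$ at the origin is $\Ho_0(\delta^{\times r}\rtimes\pi^\flat)$. Take $W$ of type $A_{r-1}$ if $\rho$ is not self-dual, of type $D_r$ if $\rho$ is orthogonal and does not occur in $\phi^\flat$, and of type $B_r$ otherwise.

\begin{lem}\label{descent}
There is an $A$-module $N$ with $M_r\cong N\otimes_AS$.
\end{lem}
\begin{proof}
The normalized intertwining operators \cite[Theorem 2.1]{Art89} are rational, and are regular and invertible at the origin. They define a semilinear action of $W$ on $V_r$, up to a constant cocycle. On the fibre at the origin they are scalars. In types $A$ and $B$ this holds because the fibre is irreducible, by \eqref{LIR}. In type $D$, each reflection is conjugate under $W(B_r)$ to a simple transposition, and $\delta\times\delta$ is irreducible.

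Rescale the operators to be the identity on this fibre. They then form an action of $W$. For a compact open subgroup $K$, averaging a basis of $V_r^K$ over $W$ gives an invariant basis, by Nakayama's lemma. So $V_r=V_r^W\otimes_AS$, and we take $N=\Ho_0(V_r^W)$.
\end{proof}

\begin{prop}\label{module}
Suppose that $\rho^\sigma\cong\rho$, that $\rho\oplus\rho^\vee\not\subset\phi^\flat$, and put $d=m(\pi^\flat)$.
\begin{enumerate}[(i)]
\item Unless $\rho$ has type III and $W$ has type $D$, the module $M_r$ is free of rank $2^rd$.
\item In the excluded case, assume that $m(\delta\rtimes\pi^\flat)=3d$. Then for $r\ge1$,
\[M_r\cong S^{2^rd}\oplus(S/x_1\cdots x_r)^{2^{r-1}d}.\]
\end{enumerate}
\end{prop}
\begin{proof}
Apply Lemma \ref{peel} to the first factor of $V_r$. In degree zero the pieces give
\begin{equation}\label{pieces}
M^\circ=(M_{r-1}\otimes S)^{\oplus2},\qquad M_{r-2}\otimes S/(x_1\pm x_j)\quad(2\le j\le r),\qquad M_{r-1}\otimes S/(x_1).
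\end{equation}
Here $M_{r-1}$ omits the variable $x_1$, the module $M_{r-2}$ omits $x_1$ and $x_j$, and $\otimes$ is extension of scalars. The forms $x_1+x_j$ occur only if $\rho$ is self-dual, and the last piece only if $\rho$ is conjugate-orthogonal. For each piece after the first, the indicated linear form kills its homology in all degrees, and is injective on the modules that precede it in \eqref{pieces}. So the connecting maps into degree zero vanish, and $M=M_r$ has a filtration with graded pieces \eqref{pieces}. In particular $M$ is finitely generated. We use induction on $r$, starting from $M_0=\CC^d$.

(i) The linear forms that occur are distinct roots of $W$. So $JM\subset M^\circ$, and Lemmas \ref{descent} and \ref{free} apply.

(ii) For $r=1$ we have $0\to S^{2d}\to M\to\CC^d\to0$. This sequence splits because $\dim M/x_1M=3d$. Let $r\ge2$. Put $\Pi=x_1\cdots x_r\in A$, and let $Q=N_{\rm tors}\otimes_AS$ be the torsion submodule of $M$.

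\emph{Step 1: $\Pi Q=0$.} By induction, the nonzero associated primes of the three kinds of pieces are among
\[(x_j);\qquad(x_1\pm x_j),\ (x_1\pm x_j,x_l);\qquad(x_1),\ (x_1,x_j),\]
where $j,l\ge2$ and $l\ne j$. Each such prime $\mathfrak p$ belongs to only one piece, and kills the $\mathfrak p$-power torsion in the localization of that piece. So it kills the $\mathfrak p$-power torsion of $M_{\mathfrak p}$.

Suppose $\mathfrak p$ is associated to $M$. Then $\mathfrak q=\mathfrak p\cap A$ is associated to $N$, so $(S/\mathfrak qS)_{\mathfrak p}$ embeds in that torsion module. Thus $A\to S$ is unramified at $\mathfrak p$, and $\mathfrak p$ contains no root. This leaves only the primes $(x_i)$, and $x_i$ kills $Q_{(x_i)}$. Hence $\Pi Q=0$.

\emph{Step 2: $M/Q$ is free.} At $(x_r)$ the modules $M$ and $M^\circ$ agree, so $Q_{(x_r)}$ has length $2^{r-1}d$. By $W$-symmetry $Q_{(x_1)}$ has the same length. This is also the length of $(M/M^\circ)_{(x_1)}$, and $M^\circ_{(x_1)}$ is torsion-free. Hence $M_{(x_1)}=M^\circ_{(x_1)}\oplus Q_{(x_1)}$.

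The image $L$ of $M^\circ$ in $M/Q$ is free of rank $2^rd$. We have just seen that $L=M/Q$ at $(x_1)$. By \eqref{pieces}, it follows that $J(M/Q)\subset L$ at every prime of height one. A free module is the intersection of its localizations at these primes, and $M/Q$ is torsion-free. So $J(M/Q)\subset L$, and Lemma \ref{free} shows that $M/Q$ is free of rank $2^rd$.

\emph{Step 3: $Q$ is free over $S/\Pi$.} The ring $\bar A=A/\Pi$ is the ring of invariants of $W(B_{r-1})$ in $\bar S=S/x_r$. Multiplication by $x_r$ on the free $\bar A$-module $S/\Pi$ has the free cokernel $\bar S$. So its kernel, which is also isomorphic to $\bar S$, commutes with tensor products over $\bar A$. Writing $[x_r]$ for the kernel of $x_r$, we get
\[M[x_r]\cong N_{\rm tors}\otimes_{\bar A}\bar S.\]
By induction, the submodule $M^\circ[x_r]$ is free of rank $2^{r-1}d$ over $\bar S$. The element $x_r$ is injective on the pieces of \eqref{pieces} with $j=r$. So $M[x_r]/M^\circ[x_r]$ is killed by $x_1\prod_{1<j<r}(x_1^2-x_j^2)$, a product of distinct positive roots of $B_{r-1}$. By Lemma \ref{free}, $N_{\rm tors}$ is free of rank $2^{r-1}d$ over $\bar A$.
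\end{proof}

\begin{proof}[Proof of Theorem \ref{tempered}]
Let $\pi=\pi(\phi,\lambda)$. By Proposition \ref{elliptic}, we may assume that some summand $\rho$ is not orthogonal or has $n_\rho\ge3$. Put $\delta=\delta_\rho$. We separate three cases.
\begin{enumerate}[(A)]
\item \emph{Types I--IV.} Write $\pi\subset\delta^{\times r}\rtimes\pi^\flat$ with $r$ maximal. If $W$ has type $A$ or $B$, this induced representation is irreducible. Proposition \ref{module}(i) gives $m(\pi)=2^rm(\pi^\flat)$, as required.

If $W$ has type $D$, then $r\ge2$. Write $\delta\rtimes\pi^\flat=\pi_+\oplus\pi_-$. The theorem holds for $\pi_\pm$, so the assumption of Proposition \ref{module}(ii) is satisfied in type III. In both types III and IV, the module
\[M_r/x_rM_r=\bigoplus_\pm\Ho_0(\delta_{x_1}\times\dots\times\delta_{x_{r-1}}\rtimes\pi_\pm)\]
is free over $S/x_r$, and hence so is each summand. Over the fraction field only the pieces (o) survive, because on every term of the other pieces a central element acts by a nonconstant function. So the summands have ranks $2^{r-1}m(\pi_\pm)$. These are therefore the multiplicities of the irreducible representations $\delta^{\times(r-1)}\rtimes\pi_\pm$, in agreement with the table.

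\item \emph{Type V.} Here $\pi=\delta^{\times n_\rho}\rtimes\pi'$, where the parameter of $\pi'$ contains neither $\rho$ nor $\rho^\vee$. By \eqref{exponent}, in a term which contributes to \eqref{orbit} each $\tau_i$ is a power of $\delta$. In degree zero, Theorem \ref{GL}(ii) forces $c=0$, and the condition on $\pi'$ forces $b=0$. Only the closed orbit remains, so
\[m(\pi)=\dim\Ho_0(\GL_{n_\rho\dim\rho}(F),\delta^{\times n_\rho})\cdot m(\pi').\]
Theorem \ref{GL}(i) gives the required factor.

\item \emph{Type VI.} Write $\pi\subset I=\delta^{\times r}\times(\delta^\sigma)^{\times r'}\rtimes\pi''$ with $r$ and $r'$ maximal. By symmetry assume $r\ge r'$. Deform the first $r$ factors, and let $M$ be the module of coinvariants. Put $\kappa=2$ if $\rho$ is self-dual and $\kappa=1$ otherwise. In Lemma \ref{peel} only (p) occurs. It has $\kappa r'$ terms, each killed by $x_1$ and equal to the analogous module for $(r-1,r'-1)$. So $M=0$ if $r>r'$, and for $r=r'$
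\[\dim_\CC M\le\kappa^r\,r!\,m(\pi'').\]
This settles the case $n_\rho\ne n_{\rho^\sigma}$: then either $r>r'$, or $m(\pi'')=0$ by induction.

Let $n_\rho=n_{\rho^\sigma}$. Lemma \ref{descent}, applied to each summand of $(\delta^\sigma)^{\times r}\rtimes\pi''$, gives $m(I)\le|W|^{-1}\dim M$. So $m(I)\le m(\pi'')$ if $W$ has type $A$ or $B$, and $m(I)\le2m(\pi'')$ in type $D$. In the other direction, the closed orbit and Theorem \ref{GL}(i) give, for every $\pi_1$ and $j$,
\[m\big((\delta\times\delta^{\sigma\vee})^{\times j}\rtimes\pi_1\big)\ge m(\pi_1).\]
In types $A$ and $B$ the representation $I$ is irreducible, and we get $m(\pi)=m(\pi'')$. In type $D$ we have $r\ge2$. Take $j=r-1$, and let $\pi_1$ be either summand of $\delta\times\delta^\sigma\rtimes\pi''$ with $\lambda_\rho=\lambda_{\rho^\sigma}$. By induction $m(\pi_1)=m(\pi'')$. So the two summands of $I$ with $\lambda_\rho=\lambda_{\rho^\sigma}$ have multiplicity $m(\pi'')$, and the other two have multiplicity $0$.\qedhere
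\end{enumerate}
\end{proof}

\section{The Prasad conjecture for $\Sp_{2n}$}\label{last}
\begin{proof}[Proof of Theorem \ref{standard}]
By Theorem \ref{tempered}, we may assume that $I(\phi,\lambda)=\tau|\det|^s\rtimes I'$. Here $\tau$ is tempered, $I'$ is a standard module whose exponents are at most $s'$, and $s>s'\ge0$. In \eqref{orbit}, Casselman's criterion gives $e(\tau_1)+e(\tau_2)\ge(a+b)s$. Applied to each inducing factor of $I'$, it also gives $e(\xi)\ge-bs'$. So \eqref{exponent} forces $a=b=0$, and
\[m(I(\phi,\lambda))=m(I')\sum_\Uu\dim\Ho_0(\Uu,\tau).\]
The summands of $\phi$ with exponent $s$ have type I or VI. By Theorem \ref{GL}(ii), the last sum is the product of their factors. We conclude by induction.
\end{proof}

It remains to compute the Galois side. Let $Z_{\tphi}\subset Z_\phi$ be the centralizers of $\tphi$ and $\phi$. Near $\tphi$, the base change map between the parameter varieties of \cite{Pra15} is modelled on
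\[\mathrm{Lie}\,Z_{\tphi}/\!/Z_{\tphi}\longrightarrow\mathrm{Lie}\,Z_\phi/\!/Z_\phi,\]
and $\deg\Phi(\tphi)$ is the length of the fibre of this map over $0$.

\begin{lem}\label{galois}
The right side of \eqref{prasad} equals $\mu(\phi,\lambda)$.
\end{lem}
\begin{proof}
We count lifts with values in $\Oo_{2n+1}(\CC)=\SO_{2n+1}(\CC)\times\{\pm1\}$. Their determinant is $1$ or $\omega$, and twisting by $\omega$ exchanges the two kinds. So this doubles the sum, and the doubled sum is a product over the classes of summands.

Put $k=n_\rho$. If $\rho^\sigma\cong\rho$, then $\rho$ has two extensions $\tilde\rho$ and $\tilde\rho\omega$. For self-dual $\rho$ they are either both self-dual or dual to each other. For orthogonal $\rho$ these alternatives are types III and IV, because the Asai representation of $\rho$ is $\mathrm{Sym}^2\tilde\rho\oplus(\omega\otimes\wedge^2\tilde\rho)$. If $\rho^\sigma\not\cong\rho$, a lift must be built from $\mathrm{Ind}_{WD_E}^{WD_F}\rho$. In type V this representation is orthogonal or symplectic according as $\rho$ is conjugate-orthogonal or conjugate-symplectic. The lifts of one class are therefore as follows, with one lift for each subgroup listed.
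\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|c|c|c}
type & factor of $Z_\phi$ & factor of $Z_{\tphi}$ & degree\\\hline
I & $\GL_k$ & $\GL_i\times\GL_{k-i}$, $0\le i\le k$ & $\binom ki$\\
II, $\tilde\rho\cong\tilde\rho^\vee$ & $\Sp_k$ & $\Sp_{2i}\times\Sp_{k-2i}$, $0\le i\le k/2$ & $\binom{k/2}i$\\
II, $\tilde\rho\not\cong\tilde\rho^\vee$ & $\Sp_k$ & $\GL_{k/2}$ & $2^{k/2}$\\
III & $\Oo_k$ & $\Oo_i\times\Oo_{k-i}$, $0\le i\le k$ & $\binom{\lfloor i/2\rfloor+\lfloor(k-i)/2\rfloor}{\lfloor i/2\rfloor}$\\
IV & $\Oo_k$ & $\GL_{k/2}$ ($k$ even) & $2^{k/2}$\\
V & $\GL_k$ & $\Oo_k$, respectively $\Sp_k$ ($k$ even) & $1$\\
VI, $n_\rho=n_{\rho^\sigma}$ & $Z\times Z$ & the diagonal $Z$ & $1$
\end{tabular}
\end{center}
In types I--IV the invariants are symmetric functions of the eigenvalues or of their squares, which gives the degrees. In types V and VI the restriction of invariants is surjective. In type III the degrees add up to $2^{(k+1)/2}$ for odd $k$, and to $2^{k/2}+2^{k/2-1}$ for even $k$.

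The image of $\pi_0(Z_{\tphi})$ is the whole of $\pi_0(\Oo_k)$ in type III, is trivial in type IV, and is the diagonal in type VI. This gives the conditions on $\lambda$ in the definition of $\mu$. It also shows that $d_0(\tphi)$ has one factor $2$ for each class of type IV and no other factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The standard modules of a generic $L$-packet are irreducible \cite[Corollaire 2.14]{MW12}. So (iii) follows from Theorem \ref{standard} and Lemma \ref{galois}.

If $\pi$ is $\mathfrak w$-generic, then $\lambda=1$ \cite{Ato17}, and every term of \eqref{prasad} is positive. This proves (ii).

If $\pi$ is distinguished, then so is $I(\phi,\lambda)$, and $\mu(\phi,\lambda)>0$. Hence $F(\phi)\ne\emptyset$, and $(\phi,\lambda)$ is $\sigma$-invariant. Since $\sigma$ carries $\mathfrak w$ to $\mathfrak w^{-1}$, the representation $\pi^\sigma$ has parameter $(\phi,\lambda)$ relative to $\mathfrak w^{-1}$. The same is true of $\pi^\vee$ by \cite{Kal13}. This proves (i).
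\end{proof}

\begin{rem}
In even dimension, Proposition \ref{stable} gives the total multiplicity of every discrete $L$-packet of a quasi-split even orthogonal group, summed over the two $F$-forms as in \cite{BPW23}, including the packets with pairs that are left open there. Individual multiplicities for orthogonal groups are not treated in this paper.
\end{rem}

\end{document}
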